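# Uniqueness and sharp stability of thin vortex rings with an arbitrary bounded core profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamin proposed to obtain stable vortex rings by maximizing kinetic energy among rearrangements of a given potential vorticity, at fixed impulse. We carry out this programme for every bounded nonnegative distribution whose support has finite volume, and every sufficiently large impulse. A maximizer exists in the rearrangement class and is unique up to axial translation. It satisfies a stability inequality that is sharp in both the energy deficit and the core thickness. We deduce quantitative nonlinear stability of each of these rings. We also justify Kelvin's speed formula, including its constant term, for unsteady rings and for all time.

## 1. Introduction

### 1.1. The problem

Let $\Pi=\{X=(r,z):r>0\}$ and $d\nu=r\,dr\,dz$. For axisymmetric Euler flow without swirl, the potential vorticity $\xi=\omega^\theta/r$ satisfies
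$$\partial_t\xi+\mathbf u\cdot\nabla\xi=0,\qquad \mathbf u=r^{-1}(-\partial_z\psi,\partial_r\psi),\qquad \psi=\mathcal G\xi=\int G(\cdot,X')\xi(X')\,d\nu(X'),\tag{1.1}$$
where
$$G(X,X')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|X-X'|^2}{rr'}\Big),\qquad F(q)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2-2\cos\theta+q}}.$$
Define circulation, impulse, energy and a weighted norm by
$$\Gamma=\int\xi\,d\nu,\quad P=\frac12\int r^2\xi\,d\nu,\quad E=\frac12\int\xi\,\mathcal G\xi\,d\nu,\quad \|\xi\|=\int(1+r^2)|\xi|\,d\nu .$$

If $\xi_0\ge0$, $\|\xi_0\|<\infty$ and $(1+r)\xi_0\in L^\infty$, then (1.1) has a unique global solution [23, 13, 11]. Its velocity is continuous, and bounded locally in time. The function $\xi$ is transported by a $\nu$-preserving flow and is continuous in time with values in $L^1(\nu)$. The quantities $\Gamma,P,E$ are conserved. "Solution" always means a solution of this kind.

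Following ideas of Kelvin and Arnold, Benjamin [4] proposed to maximize $E$ over the rearrangements of a given function with $P$ prescribed, and to deduce stability. This raises three questions:

- Is the maximum attained by a true rearrangement?
- Is the maximizer unique up to translation?
- Is the individual ring stable?

### 1.2. Previous results

*Existence.* Burton [7] found maximizers in an enlarged class that allows loss of vorticity, and excluded such loss for uniform $\xi$ and large impulse. Thin steady rings were constructed earlier by Fraenkel [15] and Friedman–Turkington [16].

*Uniqueness and stability.* These are known for the following families:

- Hill's vortex and Norbury's nearby rings (Amick–Fraenkel [2], Choi [11], Cao–Qin–Zhan–Zou [10]);
- thin rings with uniform $\xi$ (Cao–Qin–Yu–Zhan–Zou [9]);
- thin rings with vorticity function $s_+^p$, $p\ge2$ (Cao–Lai–Qin–Zhan–Zou [8]).

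For general distributions, [8] gives a criterion for the stability of the *set* of maximizers at prescribed speed. Abe–Woo [1] prove stability of the set of maximizers under a single $L^p$ constraint. These stability theorems give no rate.

*Speed.* The constant term in the speed of a thin ring is known for steady rings [15, 1]; see also Saffman [21]. For unsteady Euler rings, Guo–Jeong–Zhao [18] recently proved that the mean speed is $\frac1{4\pi}\log\frac1\varepsilon+O(1)$ globally in time. Their class of data is broad and does not determine the constant term.

### 1.3. New results

Fix a radially nonincreasing, bounded, compactly supported $\varrho\ge0$ on $\mathbb R^2$ with $\int\varrho=1$. It may have arbitrarily many jumps and plateaus. Fix also $K\ge2\|\varrho\|_{L^2}$. Put $L=\log(1/\varepsilon)$ and
$$\mathcal R_\varepsilon=\{\xi\ge0:\ \nu\{\varepsilon^2\xi>\mu\}=\varepsilon^2|\{\varrho>\mu\}|\text{ for all }\mu>0\},$$
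$$V_\varepsilon=\frac1{4\pi}\Big(\log\frac8\varepsilon-\frac12+\iint\log\frac1{|x-x'|}\,\varrho(x)\varrho(x')\,dx\,dx'\Big).$$
Write $\xi^\tau(r,z)=\xi(r,z-\tau)$. All results hold for $0<\varepsilon<\varepsilon_0$. The constants $\varepsilon_0,c,C>0$ in them depend only on $\varrho$ and $K$.

**Theorem 1 (existence and uniqueness).** *The energy attains its maximum on $\{\xi\in\mathcal R_\varepsilon:P(\xi)=\frac12\}$. The maximizers are exactly the translates $\zeta_\varepsilon^\tau$ of one function $\zeta_\varepsilon$. This function is supported within $C\varepsilon$ of $(1,0)$, and $\zeta_\varepsilon(r,z-W_\varepsilon t)$ solves (1.1) for some speed $W_\varepsilon$. Moreover,*
$$|W_\varepsilon-V_\varepsilon|+\Big\|\zeta_\varepsilon-\varepsilon^{-2}\varrho\Big(\frac{\cdot-(1,0)}\varepsilon\Big)\Big\|\le C\varepsilon L .$$

This covers Benjamin's problem for any fixed bounded distribution $\xi\geq0$ with $0<\nu\{\xi>0\}<\infty$ and large impulse $P$. Indeed, normalize $\Gamma=1$ and replace $\xi$ by $a^3\xi(a\,\cdot)$ with $a=\sqrt{2P}$. The result is the problem above with $\varepsilon=a^{-3/2}$.

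Let $\mathcal A_\varepsilon=\{\xi\ge0:\|\xi\|<\infty,\ \varepsilon\|\xi\|_{L^2(\nu)}\le K\}$. On this class define the deficit
$$\Delta(\xi)=\big(E(\zeta_\varepsilon)-E(\xi)\big)_++\operatorname{dist}_{L^1(\nu)}(\xi,\mathcal R_\varepsilon)+L|\Gamma(\xi)-1|+L|P(\xi)-\tfrac12| .$$
Both $\mathcal A_\varepsilon$ and $\Delta$ are invariant under (1.1).

**Theorem 2 (sharp stability inequality).** *For every $\xi\in\mathcal A_\varepsilon$,*
$$\inf_\tau\|\xi-\zeta_\varepsilon^\tau\|\le C\Big(\sqrt{\Delta(\xi)}+\frac{\Delta(\xi)}{\varepsilon L}\Big).\tag{1.2}$$
*Both terms are sharp: for each $a\in(0,c)$ there is $\xi\in\mathcal R_\varepsilon$ with $P(\xi)=\frac12$, $\inf_\tau\|\xi-\zeta_\varepsilon^\tau\|\ge ca$ and $\Delta(\xi)\le C\min\{a^2,\varepsilon La\}$.*

**Theorem 3 (dynamics).** *Let $\xi(t)$ be a solution with $\xi_0\in\mathcal A_\varepsilon$.*

*(a) If $\delta=\|\xi_0-\zeta_\varepsilon\|$, then $\inf_\tau\|\xi(t)-\zeta^\tau_\varepsilon\|\le C(\sqrt{L\delta}+\delta/\varepsilon)$ for all $t$.*

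*(b) If $\Delta=\Delta(\xi_0)\le1$, there is a $C^1$ function $\tau(t)$ such that, for all $t$,*
$$\|\xi(t)-\zeta_\varepsilon^{\tau(t)}\|\le C\Big(\sqrt\Delta+\frac\Delta{\varepsilon L}\Big),\qquad \int\min\{|X-(1,\tau(t))|,1\}\,\xi(t)\,d\nu\le C\Big(\varepsilon+\frac\Delta L\Big),$$
$$|\tau'(t)-V_\varepsilon|\le C(\sqrt\Delta+\varepsilon L).$$

*(c) If $\omega_0^\theta=\varepsilon^{-2}\varrho((X-(1,0))/\varepsilon)$, then $\Delta\le C\varepsilon$. Hence $\tau'(t)=V_\varepsilon+O(\sqrt\varepsilon)$ uniformly in time.*

For a uniform circular core of radius $\varepsilon$, part (c) gives Kelvin's speed $\frac1{4\pi}(\log\frac8\varepsilon-\frac14)$.

The uniqueness in Theorem 1 is among maximizers, not among all steady rings. The perturbations in Theorem 3 are axisymmetric, without swirl, and have nonnegative vorticity.

### 1.4. Method

The starting point is Wang's treatment [24] of planar vortex pairs with prescribed impulse, which builds on Turkington [22]. Energy comparison confines the vorticity to a core of size $\varepsilon$, although the domain is unbounded and the speed is unknown. Riesz's inequality then identifies the limiting profile, as in Burchard–Guo [5]. Section 4 turns this confinement into a quantitative statement about all near-maximizers for rings.

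Uniqueness needs a further argument, because the vorticity function is unknown and merely monotone, so the elliptic equation cannot be linearized. In Section 3 we instead expand the energy one level set at a time, with estimates that remain uniform as the level sets shrink to a point. Related reductions to a spectral problem, for radial extremizers, appear in Christ [12] and Lemou–Méhats–Raphaël [19]. For the planar logarithmic energy, whose maximizer is explicit, the sharp inequality is due to Yan–Yao [25].

## 2. The kernel

We use the following standard facts [14, §2], [11, §2]. The function $F$ is positive and smooth, and as $q\to0$,
$$F(q)=\log\frac8{\sqrt q}-2+O(q|\log q|),\qquad qF'(q)=-\frac12+O(q|\log q|).\tag{2.1}$$
As $q\to\infty$, $F+q|F'|=O(q^{-3/2})$. If $g\in L^2(\nu)$ and $\|g\|<\infty$, then $2E(g)=\int r^{-2}|\nabla\mathcal Gg|^2d\nu$. In particular, $E$ is convex.

Introduce *core coordinates*
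$$x=\Big(\frac{r^2-1}{2\varepsilon},\frac z\varepsilon\Big),\qquad w(x)=\varepsilon^2\xi(X).$$
Then $\xi\,d\nu=w\,dx$ and $P=\frac12\Gamma+\varepsilon\int x_1w$. The class $\mathcal R_\varepsilon$ becomes the class of Lebesgue rearrangements of $\varrho$ on $\{x_1>-1/(2\varepsilon)\}$.

We write $E(w)=E(\xi)$, and $G_\varepsilon$ for the kernel and its integral operator in these coordinates. The function $\varphi=G_\varepsilon g$ satisfies
$$\mathcal L\varphi:=-\partial_1^2\varphi-\frac{\partial_2^2\varphi}{1+2\varepsilon x_1}=g,\qquad \int g\varphi=\int\Big((\partial_1\varphi)^2+\frac{(\partial_2\varphi)^2}{1+2\varepsilon x_1}\Big).\tag{2.2}$$

Throughout, $d=|X-X'|$ and $q=d^2/(rr')$. For $x,x'$ in a fixed disc,
$$q=\varepsilon^2|x-x'|^2(1+O(\varepsilon)),\qquad \nabla_x\log q=\frac{2(x-x')}{|x-x'|^2}+O\Big(\frac\varepsilon{|x-x'|}\Big).$$
Put $N(x)=-\frac1{2\pi}\log|x|$ and $\Lambda=\frac1{2\pi}(L+\log8-2)$. By (2.1), on such a disc,
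$$G_\varepsilon=\Lambda+N(x-x')+H,\qquad |H|\le C\varepsilon\big(L+\big|\log|x-x'|\big|\big),\qquad|\nabla_xH|\le\frac{C\varepsilon L}{|x-x'|}.\tag{2.3}$$

Let $S=(r^{-1}\partial_r+r'^{-1}\partial_{r'})G$. This is the derivative of $G$ when both points are translated in the variable $r^2/2$. With $p=r^{-2}+r'^{-2}$,
$$2\pi S=\sqrt{rr'}\Big[\frac p2F(q)-qF'(q)\Big(p+\frac{2(r-r')^2}{rr'd^2}\Big)\Big].$$
Hence, for $r,r'\in[\frac18,4]$ and $d\le1$,
$$2\pi S=L+k(x-x')+O\big((|r-1|+|r'-1|+d)(1+|\log d|)\big),\tag{2.4}$$
where $k(x)=\log\frac8{|x|}-1+\frac{x_1^2}{|x|^2}$. Since $\varrho$ is radial,
$$4\pi V_\varepsilon=L+\iint k(x-x')\varrho(x)\varrho(x').\tag{2.5}$$

Finally, the bounds $F+q|F'|\le Cq^{-1/2}$ and $q|F'|\le C$ give
$$|\nabla_XG|\le C(1+r')/d\qquad\text{for }r\in[\tfrac18,4],\ X'\in\Pi.\tag{2.6}$$

## 3. The localized problem

Let $M=\|\varrho\|_\infty$. For $0\le\mu<M$, the set $\{\varrho>\mu\}$ is, up to a null set, a disc $B_{s_\mu}$ centred at $0$, with $0<s_\mu\le s_0$. Put
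$$\Psi_0=N*\varrho,\qquad\Omega(\rho)=-\Psi_0'(\rho)/\rho .$$
Then $\Omega(\rho)$ is half the mean of $\varrho$ over $B_\rho$, so it is positive, continuous and nonincreasing.

Fix a disc $B$ centred at $0$, of radius greater than $s_0+2$. In this section constants may depend on $B$, and $\varepsilon$ is small depending on $B$. Let $\mathcal R$ be the set of rearrangements of $\varrho$ on $B$, and $\overline{\mathcal R}$ its weak closure in $L^2(B)$. A superscript $0$ imposes the constraint $\int xw=0$.

We use two results of Burton [6]:

- The set $\overline{\mathcal R}$ is convex and weakly compact.
- If all level sets of $\Psi\in L^2(B)$ are null, then $\int\Psi w$ has a unique maximizer on $\overline{\mathcal R}$. It belongs to $\mathcal R$ and is a nondecreasing function of $\Psi$.

By weak limits, every $w\in\overline{\mathcal R}$ satisfies $0\le w\le M$, $\int w=1$ and $\|w\|_2\le\|\varrho\|_2$. Also $\int_Aw\le\int_{B_s}\varrho$ whenever $|A|=\pi s^2$.

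The energy is weakly continuous on $\overline{\mathcal R}$. Choose any maximizer $v=v_\varepsilon$ of $E$ on $\overline{\mathcal R}^0$.

### 3.1. Structure of the maximizer

**Lemma 4.** *Let $\varepsilon\to0$.*

*(i) If $w_\varepsilon\in\overline{\mathcal R}^0$ and $E(v)-E(w_\varepsilon)\to0$, then $w_\varepsilon\to\varrho$ in $L^p$ for all $p<\infty$. In particular $v\to\varrho$.*

*(ii) There is $\lambda=\lambda_\varepsilon\in\mathbb R^2$ such that $\Psi:=G_\varepsilon v-\Lambda-\lambda\cdot x$ converges to $\Psi_0$ in $C^1(\overline B)$. For small $\varepsilon$, the level sets of $\Psi$ are null, $v\in\mathcal R^0$, and $v$ is a nondecreasing function of $\Psi$ on $B$.*

*Proof.* (i) Let $E_0(w)=\frac12\int w\,N*w$. By (2.3), $E=\Lambda/2+E_0+O(\varepsilon L)$ on $\overline{\mathcal R}$. Thus any weak limit point $w$ satisfies $E_0(w)\ge E_0(\varrho)$.

Let $w^*$ be its symmetric decreasing rearrangement, and write $m_f(s)=\int_{B_s}f$. Newton's theorem gives
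$$E_0(\varrho)-E_0(w^*)=\frac1{4\pi}\int_0^\infty(m_\varrho^2-m_{w^*}^2)\frac{ds}s,$$
and $m_{w^*}\le m_\varrho$. Riesz's inequality gives $E_0(w)\le E_0(w^*)$, with equality only if $w$ is a translate of $w^*$ [20, Theorem 3.9]. Since $\int xw=0$, we get $w=w^*=\varrho$. The bounds $\|w_\varepsilon\|_2\le\|\varrho\|_2$ and $w_\varepsilon\le M$ make the convergence strong.

(ii) By the first variation, $v$ maximizes $\int wG_\varepsilon v$ on $\overline{\mathcal R}^0$. The function
$$a\mapsto\max\Big\{\int wG_\varepsilon v:\ w\in\overline{\mathcal R},\ \int xw=a\Big\}$$
is concave, and its domain contains the unit disc. Let $\lambda$ be a supergradient at $0$. Then $v$ maximizes $\int\Psi w$ on all of $\overline{\mathcal R}$.

By (i) and (2.3), $G_\varepsilon v-\Lambda\to\Psi_0$ in $C^1(\overline B)$. Testing with $\varrho(\cdot-a)$ gives, uniformly for $|a|\le1$,
$$-\lambda\cdot a\le\int\Psi_0\,(\varrho-\varrho(\cdot-a))+o(1).$$
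The integral is an even $C^1$ function of $a$ vanishing at $0$, so it is $o(|a|)$. Hence $\lambda\to0$.

Suppose that $Z=\{\Psi=b\}$ has positive measure. Since $\Psi\in W^{2,2}(B)$, we have $\nabla\Psi=0$ and $v=\mathcal L\Psi=0$ a.e. on $Z$. Critical points of $\Psi$ tend to $0$, so $b=\Psi_0(0)+o(1)$ and $|\{\Psi\ge b\}|=o(1)$. Therefore $v>0$ on a subset of $\{\Psi<b\}$ of positive measure. Exchanging part of that subset with part of $Z$ keeps us in $\overline{\mathcal R}$ and increases $\int\Psi v$. This is a contradiction, so Burton's theorem applies. ∎

Thus, for $0<\mu<M$ and up to null sets,
$$\{v>\mu\}=A_\mu:=\{x\in B:\Psi>c_\mu\},\qquad|A_\mu|=\pi s_\mu^2,\qquad A_\mu\subset B_{s_0+1}.$$
Let $x_0$ be a maximum point of $\Psi$ on $\overline B$, so that $x_0\to0$. We use polar coordinates $(\rho,\theta)$ about $x_0$. Convergence in $C^1$ does not control the shape of the smallest level sets. The next lemma does.

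**Lemma 5.** *For small $\varepsilon$ and all $x\in B$,*
$$|\nabla\Psi(x)+\Omega(\rho)(x-x_0)|\le\tfrac14\rho\,\Omega(\rho).\tag{3.1}$$

*Proof.* Suppose that (3.1) fails somewhere along a sequence $\varepsilon\to0$. Let $\rho_*>0$ be the supremum of the radii at which it fails. The left side tends to zero uniformly, so $\rho_*\to0$. By continuity, (3.1) holds for $\rho\ge\rho_*$, with equality at some $x_*$ satisfying $|x_*-x_0|=\rho_*$.

Fix $\delta\in(0,M/2)$, and put $\bar\mu=M-\delta$ and $\bar s=s_{\bar\mu}$. On $(0,\bar s]$ we have $M/4\le\bar\mu/2\le\Omega\le M/2$. Decompose
$$\Psi=\Psi^\flat+\int_{\bar\mu}^MU_\mu\,d\mu,\qquad U_\mu=G_\varepsilon1_{A_\mu}.$$

*The lower levels.* The gradient of $\Psi^\flat$ converges uniformly to $\nabla N*\min(\varrho,\bar\mu)$, which equals $-\bar\mu x/2$ on $B_{\bar s}$. For small $\varepsilon$, $\mathcal L\Psi^\flat=\min(v,\bar\mu)=\bar\mu$ on $B_{\bar s/2}$. Interior Schauder estimates give $\nabla^2\Psi^\flat\to-\frac{\bar\mu}2I$ uniformly on $B_{\bar s/4}$. Hence
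$$\nabla\Psi^\flat(x_*)-\nabla\Psi^\flat(x_0)=-\tfrac{\bar\mu}2(x_*-x_0)+o(\rho_*).$$

*The upper levels.* We claim that, with $C_1$ independent of $\delta$,
$$|\nabla U_\mu(x_*)-\nabla U_\mu(x_0)|\le C_1\rho_*\qquad(\bar\mu<\mu<M).$$
Write $s=s_\mu\le\bar s$. By (2.3), $|\nabla U_\mu|\le Cs$ on $B$. This proves the claim if $s<8\rho_*$.

Let $s\ge8\rho_*$. Since $|A_\mu|=\pi s^2$, some point of $A_\mu$ has $\rho\ge3s/4$. Move from it along its ray to $\rho=s/4$. By (3.1), $\Psi$ increases by at least
$$\int_{s/4}^{3s/4}\frac34\cdot\frac M4\,\rho\,d\rho=\frac{6Ms^2}{128}.$$
Again by (3.1), the oscillation of $\Psi$ on the circle $\rho=s/4$ is at most $\pi Ms^2/128$. So $\Psi>c_\mu$ on that circle. Since $\mathcal L\Psi\ge0$, the minimum principle gives $B_{s/4}(x_0)\subset A_\mu$.

Thus $\mathcal LU_\mu=1$ and $|\nabla U_\mu|\le Cs$ on that disc. Rescaled interior estimates give $|\nabla^2U_\mu|\le C$ for $\rho\le s/8$, which proves the claim.

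Since $\nabla\Psi(x_0)=0$, the left side of (3.1) at $x_*$ is at most $((C_1+1)\delta+o(1))\rho_*$. The right side is at least $M\rho_*/16$. For small $\delta$ this contradicts equality. ∎

By Lemma 5, $c\rho\le-\partial_\rho\Psi\le C\rho$ on $B$, and $\Psi(x_0)-\Psi$ is comparable to $\rho^2$. Hence, uniformly in $\mu$ and $\varepsilon$,
$$A_\mu=\{\rho<b_\mu(\theta)\},\qquad C_0^{-1}s_\mu\le b_\mu\le C_0s_\mu,\qquad|\Psi-c_\mu|\ge c\,|\rho^2-b_\mu(\theta)^2|\ \text{ on }B.\tag{3.2}$$

In particular $|\{|\Psi-c_\mu|\le a\}|\le Ca$. Suppose that an area-preserving affine map $\mathcal T$ and its inverse move points of $B$ by at most $a\le1$. Then the symmetric difference of $A_\mu$ and $\mathcal T^{-1}A_\mu$ lies in $\{|\Psi-c_\mu|\le Ca\}$. Integrating in $\mu$ gives
$$\|v\circ\mathcal T-v\|_1\le Ca,\qquad\int\Psi\,(v-v\circ\mathcal T)\le Ca^2.\tag{3.3}$$

### 3.2. Two inequalities

**Lemma 6.** *Let $A'\subset B$ satisfy $|A'|=|A_\mu|$. Put $g=1_{A'}-1_{A_\mu}$ and $D=-\int\Psi g=\int|\Psi-c_\mu||g|$. Then, uniformly in $\mu$ and $\varepsilon$,*
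$$\|g\|_1\le C\sqrt D,\qquad\Big|\int\varphi g\Big|\le C\sqrt D\,\|\nabla\varphi\|_{L^2(B)}\quad\text{for }\varphi\in H^1(B).$$

*Proof.* Since $\int g=0$, we may subtract constants from $\varphi$. Extend $\varphi$ to $\mathbb R^2$ with comparable Dirichlet integral, and normalize that integral to $1$.

By (3.2), it suffices to prove the bounds with $D'=\int|\rho^2-b_\mu^2||g|$ in place of $D$. These bounds are invariant under dilation about $x_0$. So assume that $s_\mu=1$ and that $\varphi$ has mean zero on $\{\rho<1\}$.

Put $e(\theta)=\int|g|\rho\,d\rho$. Since $|g|\le1$, the substitution $\rho\mapsto\rho^2$ shows that $\int|\rho^2-b_\mu^2||g|\rho\,d\rho\ge e^2/2$. Thus $\int e^2d\theta\le2D'$, which gives the first bound.

For the second bound, split the plane into three regions.

- On $\{1/(2C_0)\le\rho\le2C_0\}$, the one-dimensional Sobolev inequality and Poincaré's inequality give $\int\sup_\rho|\varphi|^2d\theta\le C$. This region contributes at most $C\|e\|_{L^2}\le C\sqrt{D'}$.
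- On the inner disc, $\int|g|\le CD'$. Apply the Cauchy–Schwarz and Poincaré inequalities.
- On the shell $\{2^jC_0\le\rho\le2^{j+1}C_0\}$, $j\ge1$, the set $\{g\ne0\}$ has measure at most $\min(\pi,C4^{-j}D')$. Poincaré–Sobolev on successive dyadic discs bounds the $L^4$ norm of $\varphi$ there by $Cj2^{j/2}$. By Hölder's inequality, the shell contributes at most $Cj2^{-j/2}\sqrt{D'}$.

Summing proves the lemma. ∎

In the next lemma, polar coordinates are centred at $0$, and $\bar\varphi$ is the angular mean. Define
$$Q_\mu(\varphi)=\frac1{\Omega(s_\mu)}\int_0^{2\pi}|\varphi(s_\mu,\theta)-\bar\varphi(s_\mu)|^2d\theta .$$
The proof is a ground-state substitution; compare [17, 19] for smooth profiles.

**Lemma 7.** *If $\varphi\in H^1_{\rm loc}(\mathbb R^2)$ and $\nabla\varphi\in L^2$, then $\int_0^MQ_\mu(\varphi)\,d\mu\le\int|\nabla\varphi|^2$. Equality forces $\varphi=a\cdot\nabla\Psi_0+\mathrm{const}$ for some $a\in\mathbb R^2$.*

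*Proof.* The positive, locally Lipschitz function $\beta=\rho\Omega$ satisfies $\beta'+\beta/\rho=\varrho$. Therefore $(\rho\beta')'=\beta/\rho+\rho\varrho'$ as measures. Here $-\varrho'$ is the image of $d\mu$ under $\mu\mapsto s_\mu$.

For $f\in C_c^1(0,\infty)$, test this identity with $|f|^2/\beta$ to obtain
$$\int_0^\infty\Big(|f'|^2+\frac{|f|^2}{\rho^2}\Big)\rho\,d\rho=\int_0^M\frac{|f(s_\mu)|^2}{\Omega(s_\mu)}d\mu+\int_0^\infty\beta^2\Big|\Big(\frac f\beta\Big)'\Big|^2\rho\,d\rho .$$
The left side is the squared $H^1(\mathbb R)$ norm in the variable $\log\rho$. By density and Fatou's lemma, "$\ge$" holds whenever it is finite.

Apply this to the coefficients of $\varphi=\sum\varphi_n(\rho)e^{in\theta}$ with $n\neq0$:
$$\int|\nabla\varphi|^2-\int_0^MQ_\mu\,d\mu\ge2\pi\int_0^\infty\Big[|\varphi_0'|^2+\sum_{n\ne0}\Big(\beta^2\Big|\Big(\frac{\varphi_n}\beta\Big)'\Big|^2+\frac{n^2-1}{\rho^2}|\varphi_n|^2\Big)\Big]\rho\,d\rho .$$
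In the case of equality, $\varphi_0$ is constant, $\varphi_{\pm1}$ are multiples of $\beta=-\Psi_0'$, and all other modes vanish. ∎

### 3.3. Coercivity

**Proposition 8.** *For small $\varepsilon$ and all $w\in\mathcal R^0$, $\ E(v)-E(w)\ge c\|w-v\|_1^2$.*

*Proof.* Put
$$g=w-v,\quad g_\mu=1_{\{w>\mu\}}-1_{A_\mu},\quad D_\mu=-\int\Psi g_\mu\ge0,\quad D=\int_0^MD_\mu\,d\mu,\quad\sigma^2=\int gG_\varepsilon g .$$
Since $g=\int_0^Mg_\mu\,d\mu$ has zero mass and zero first moments,
$$E(v)-E(w)=D-\sigma^2/2.\tag{3.4}$$
Lemma 6 gives $\|g\|_1^2\le CD$. So it suffices to prove $\sigma^2\le2(1-c)D$.

If this fails, there is a sequence $\varepsilon\to0$, with corresponding $w$, such that $\sigma>0$ and $\sigma^2\ge(2-o(1))D$. Since $D$ is bounded, (3.4) and Lemma 4(i) give $w\to\varrho$. Hence $D\to0$, and along a subsequence $D_\mu\to0$ for a.e. $\mu$.

*Step 1: a limiting potential.* Let $\varphi_\varepsilon$ be $G_\varepsilon g/\sigma$ minus its mean on $B$. By (2.2), a subsequence converges weakly in $H^1$ of every disc to some $\varphi$ with $\int_{\mathbb R^2}|\nabla\varphi|^2\le1$.

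Let $\chi\in C_c^\infty$ equal $1$ near $\overline B$. Then $\int\varphi_\varepsilon\mathcal L(\chi x_i)=\sigma^{-1}\int x_ig=0$. In the limit,
$$\int\varphi\,(\partial_1^2+\partial_2^2)(\chi x_i)=0,\qquad i=1,2.\tag{3.5}$$

*Step 2: the sharp bound on one level.* Set
$$\kappa_\varepsilon(\mu)=\frac{(\int\varphi_\varepsilon g_\mu)^2}{2D_\mu},$$
with $\kappa_\varepsilon(\mu)=0$ if $D_\mu=0$. Lemma 6 gives $\kappa_\varepsilon\le C$. We claim that
$$\limsup\kappa_\varepsilon(\mu)\le Q_\mu(\varphi)\quad\text{whenever }D_\mu\to0.\tag{3.6}$$

Fix such a $\mu$, write $s=s_\mu$, and fix a small $\eta>0$. Subtract the constant $\bar\varphi(s)$ from $\varphi_\varepsilon$ and $\varphi$. By Lemma 4(ii), $b_\mu\to s$ uniformly in $\theta$.

Outside the annulus $\mathcal N=\{|\rho-s|\le\eta\}$, (3.2) bounds $|\Psi-c_\mu|$ below by a positive constant. There the set $\{g_\mu\ne0\}$ has measure $O(D_\mu)$. Since $\varphi_\varepsilon$ is bounded in $L^4(B)$, this region contributes $O(D_\mu^{3/4})=o(\sqrt{D_\mu})$ to $\int\varphi_\varepsilon g_\mu$.

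On $\mathcal N$, for small $\varepsilon$, we have $-\partial_\rho\Psi\ge\Omega_\eta\rho$, where $\Omega_\eta=(1-\eta)\Omega(s+\eta)$. Put $e_\pm(\theta)=\int_{s-\eta}^{s+\eta}(g_\mu)_\pm\,\rho\,d\rho$. The positive and negative parts of $g_\mu$ lie on opposite sides of $b_\mu(\theta)$. Integrating in the variable $\rho^2/2$ therefore gives
$$2D_\mu\ge\Omega_\eta\int(e_+^2+e_-^2)\,d\theta .$$

The oscillation of $\varphi_\varepsilon$ along the radial segments of $\mathcal N$ has $L^2(d\theta)$ norm at most $C\sqrt{\eta/s}$. Replace $\varphi_\varepsilon(\rho,\theta)$ by $\varphi_\varepsilon(s,\theta)$ and use $(e_+-e_-)^2\le e_+^2+e_-^2$. This yields
$$\Big|\int_{\mathcal N}\varphi_\varepsilon g_\mu\Big|\le\Big(\|\varphi_\varepsilon(s,\cdot)\|_{L^2(d\theta)}+C\sqrt{\eta/s}\Big)\Big(\frac{2D_\mu}{\Omega_\eta}\Big)^{1/2}.$$
Since $x_0\to0$ and the trace map is compact, $\varphi_\varepsilon(s,\cdot)\to\varphi(s,\cdot)$ in $L^2(d\theta)$. Letting $\varepsilon\to0$ and then $\eta\to0$ proves (3.6).

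*Step 3: conclusion.* By Cauchy–Schwarz,
$$\sigma^2=\Big(\int\varphi_\varepsilon g\Big)^2\le2D\int_0^M\kappa_\varepsilon\,d\mu .$$
Thus $\liminf\int\kappa_\varepsilon\,d\mu\ge1$. The bound $\kappa_\varepsilon\le C$, (3.6) and Fatou's lemma give
$$\int_0^MQ_\mu(\varphi)\,d\mu\ge1\ge\int|\nabla\varphi|^2 .$$
By Lemma 7, $\varphi=a\cdot\nabla\Psi_0+\mathrm{const}$. For this $\varphi$, the integral in (3.5) equals $a_i$. Hence $\varphi$ is constant and every $Q_\mu(\varphi)$ vanishes, a contradiction. ∎

Take $w=\varrho$. Since $E_0(v)\le E_0(\varrho)$, Proposition 8 and (2.3) give
$$c\|v-\varrho\|_1^2\le E(v)-E(\varrho)\le C\varepsilon L\|v-\varrho\|_1.$$
Therefore
$$\|v-\varrho\|_1\le C\varepsilon L,\qquad0\le E(v)-E(\varrho)\le C\varepsilon^2L^2.\tag{3.7}$$

**Remark.** This section used only (2.2) and (2.3). It also applies to the rescaled Green function of the half-plane, with $\mathcal L=-\partial_1^2-\partial_2^2$. Wang [24, Theorem 1.2] proves that his planar maximizers exist and have supports of diameter $O(\varepsilon)$. For bounded profiles, Proposition 8 therefore shows that these vortex pairs are also unique up to translation.

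## 4. Removing the localization

Let $\zeta_\varepsilon$ be the function on $\Pi$ that corresponds to $v$, where $B=B_{4R}$ and $R>\max(3,2s_0)$ is chosen below. Define $\Delta$ using this $\zeta_\varepsilon$. Put
$$\ell(X,X')=\min\{L,\log_+(d/\varepsilon)\}.$$
This function satisfies the triangle inequality up to an additive $\log2$.

Given $X_0=(r_0,z_0)$, write
$$U=\{|X-X_0|<R\varepsilon\},\qquad\Theta(X)=\ell(X,X_0)+L(r-1)^2 .$$
The function $d^{-1}\log(d/\varepsilon)$ decreases for $d\geq 3\varepsilon$. Consequently,
$$L\min\{|X-X_0|,1\}\le\Theta\quad\text{and}\quad1+r^2\le C\Theta\qquad\text{outside }U.\tag{4.1}$$

**Proposition 9.** *There is $R=R(\varrho,K)$ such that the following holds for small $\varepsilon$. If $\xi\in\mathcal A_\varepsilon$ and $\Delta=\Delta(\xi)\le1$, there exist $X_0$ and $\tilde\xi\in\mathcal R_\varepsilon$, vanishing outside $U$, such that*
$$\int_U|\xi-\tilde\xi|\,d\nu+\int_{\Pi\setminus U}\Theta\xi\,d\nu+L|h|+\|\tilde w-v\|_1^2\le C\Delta.\tag{4.2}$$
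*Here $h=P(\tilde\xi)-\frac12$, and $\tilde w\in\mathcal R^0$ is obtained by writing $\tilde\xi$ in core coordinates and translating its centre of mass to $0$.*

*Proof.* Until $R$ is fixed, constants without a subscript are independent of $R$. We have $\Gamma=1+O(1/L)$ and $P=\frac12+O(1/L)$. Also $E(\xi)\ge E(\varrho)-1\ge L/(4\pi)-C$.

*Step 1: concentration* (compare [3, 18]). We have $F(q)\le C+\log_+q^{-1/2}$ and
$$\log_+(1/d)=L-\ell+\log_+(\varepsilon/d).$$
The $L^2$ bound on $\xi$ gives
$$\int\log_+(\varepsilon/d)\,\xi(X')\,d\nu(X')\le C\sqrt{1+r}.\tag{4.3}$$
Therefore $\psi=\mathcal G\xi$ satisfies
$$2\pi\psi(X)\le\sqrt r\int\sqrt{r'}\,\big(L-\ell(X,X')\big)\xi(X')\,d\nu(X')+C(1+r^2).\tag{4.4}$$

Let $J=\int\sqrt r\,\xi\,d\nu$ and $I=\int(r-1)^2\xi\,d\nu$. The elementary inequality
$$\sqrt r\le\tfrac14(3+r^2)-\tfrac14(r-1)^2\tag{4.5}$$
gives $J\le1+C/L-I/4$. Integrating (4.4) against $\xi$ gives
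$$L-C\le LJ^2-\iint\sqrt{rr'}\,\ell\,\xi\xi .$$
Hence $|J-1|+I\le C/L$, and the double integral is bounded.

The mass in $\{r<\frac12\}$ is at most $4I\le C/L$, and $\ell\le L$. So $\iint\ell\,\xi\xi\le C$ as well. By averaging, there is $X_0$ with
$$L(r_0-1)^2+\int\Theta\xi\,d\nu\le C.\tag{4.6}$$

*Step 2: the stream function in a moving frame.* Put $\Phi=\psi-\frac L{8\pi}(3+r^2)$. We claim that, for each fixed $a$ and small $\varepsilon$,
$$\Phi\le C-c\Theta\ \text{ on }\Pi,\qquad\Phi\ge-C_a\ \text{ on }\{|X-X_0|\le a\varepsilon\}.\tag{4.7}$$

The triangle inequality for $\ell$, applied on $\{r'\ge\frac12\}$, and (4.6) give
$$\int\sqrt{r'}\,\ell(X,X')\xi(X')\,d\nu(X')\ge c\,\ell(X,X_0)-C.$$
By (4.4) and (4.5),
$$2\pi\Phi\le-\tfrac L4(r-1)^2-c\sqrt r\,\ell(X,X_0)+C(1+r^2).$$
This implies the upper bound in (4.7), because $L$ is large and $\ell\le4L(r-1)^2$ when $r<\frac12$.

For the lower bound, discard the nonnegative contribution of $r'\notin[\frac12,2]$ to $\psi$. On the remaining set use $F\ge L-\ell-C$. This gives
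$$2\pi\psi\ge L\sqrt r\,(J-CI)-C_a\ge L\sqrt r-C_a.$$
Finally, by (4.6), $\sqrt r-\frac14(3+r^2)\ge-C(r-1)^2\ge-C/L$ on the disc in question.

*Step 3: moving the tail into the core.* Since $\mathcal R_\varepsilon$ is closed in $L^1(\nu)$, there is $\xi_1\in\mathcal R_\varepsilon$ with $\|\xi-\xi_1\|_{L^1(\nu)}\le2\Delta$. Put
$$m=\int_{\Pi\setminus U}\xi\,d\nu,\qquad T=\int_{\Pi\setminus U}\Theta\xi\,d\nu\ge m\log R .$$

The disc $U_0=\{|X-X_0|<2s_0\varepsilon\}\subset U$ has $\nu$-measure larger than $\nu\{\xi_1>0\}$. So $\xi_11_{\Pi\setminus U}$ has a rearrangement $\vartheta$ carried by $U_0\cap\{\xi_1=0\}$. Set $\tilde\xi=\xi_11_U+\vartheta\in\mathcal R_\varepsilon$. Then
$$\int\vartheta\,d\nu\le m+2\Delta,\qquad\int_U|\xi-\tilde\xi|\,d\nu\le m+4\Delta.\tag{4.8}$$

Let $\mathcal E=E-\frac L{4\pi}P$. By convexity of $E$ and (4.7),
$$\mathcal E(\tilde\xi)-\mathcal E(\xi)\ge\int\Phi\,(\tilde\xi-\xi)\,d\nu+\frac{3L}{8\pi}(1-\Gamma(\xi))\ge cT-Cm-C_R\Delta .$$
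The coefficient of $m$ is independent of $R$ because $\vartheta$ is carried by $U_0$. Now fix $R$ so large that $Cm\le cT/2$. After renaming constants,
$$\mathcal E(\tilde\xi)-\mathcal E(\xi)\ge cT-C\Delta.\tag{4.9}$$

*Step 4: restoring the impulse.* We have $|r^2-r_0^2|\le C\varepsilon$ on $U$, and $|r^2-r_0^2|\le C\Theta/L$ outside $U$. Also
$$h=P(\xi)-\tfrac12+\tfrac12\int(r^2-r_0^2)(\tilde\xi-\xi)\,d\nu+\tfrac12r_0^2(1-\Gamma(\xi)).$$
Consequently, using $T\le C$ from (4.6),
$$|h|\le C(T+\Delta)/L\le C/L.\tag{4.10}$$

Translate $\tilde\xi$ continuously by $-h$ in the variable $r^2/2$. During this translation its support has diameter $O(\varepsilon)$ and lies in $\{|r-1|\le C/L\}$. By (2.4), the derivative of the energy with respect to the impulse is
$$\tfrac12\iint S\,\tilde\xi\tilde\xi=\frac L{4\pi}+O(1).$$
Hence $|\mathcal E(\tilde w)-\mathcal E(\tilde\xi)|\le C|h|$.

The function $\tilde w$ is supported in $B_{4R}$, so Proposition 8 applies to it. Together with (4.9) and (4.10), it gives
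$$\Delta\ge E(v)-E(\xi)\ge c\|\tilde w-v\|_1^2+cT-C\Delta-C(T+\Delta)/L .$$
For large $L$ this yields $\|\tilde w-v\|_1^2+T\le C\Delta$. With (4.8) and (4.10), we obtain (4.2). ∎

### Proof of Theorem 2

If $\Delta\ge1$, then $\|\xi-\zeta_\varepsilon\|\le4+C\Delta/L$, and (1.2) follows.

If $\Delta\le1$, put $\tau_0=\int z\tilde\xi\,d\nu$. By (4.1) and (4.2), $\|\xi-\tilde\xi\|\le C\Delta$. In core coordinates, $\tilde\xi$ is $\tilde w$ translated by $(h,\tau_0)/\varepsilon$. By (3.3), $\|v(\cdot-b)-v\|_1\le C|b|$ for $|b|\le 1$, and this is trivial for $|b|>1$. Hence
$$\|\xi-\zeta_\varepsilon^{\tau_0}\|\le C\Big(\sqrt\Delta+\frac{|h|}\varepsilon\Big)\le C\Big(\sqrt\Delta+\frac\Delta{\varepsilon L}\Big).\tag{4.11}$$

For sharpness we give two examples and use the one with the smaller deficit.

First take $w(x)=v(e^{-a}x_1,e^ax_2)\in\mathcal R^0$. By (3.3) and (3.4), $\Delta\le Ca^2$. On the other hand, $\int x_1^2(w-v)\ge ca$, and this moment is unchanged by axial translations. So the distance to the orbit is at least $ca$.

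Next take $v(x_1+a,x_2)$. Its impulse is $\frac12-\varepsilon a$, and by (2.4) its energy is at least $E(v)-C\varepsilon La$. Restore the impulse by translating a piece of arbitrarily small mass far in the $x_1$ direction. Since $G\ge0$ and the stream function is bounded on the core, the further loss of energy is arbitrarily small. Thus $\Delta\le C\varepsilon La$. Testing against a bounded truncation of $x_1$ shows that the distance to the orbit is at least $ca$. ∎

### Proof of Theorem 1

Suppose $\xi\in\mathcal R_\varepsilon$, $P(\xi)=\frac12$ and $E(\xi)\ge E(\zeta_\varepsilon)$. Then $\Delta(\xi)=0$, so $\xi=\zeta_\varepsilon^{\tau_0}$ by (4.11). This proves maximality and uniqueness.

By Lemma 4, $v=f(\Psi)$ on $B$ with $f$ bounded and nondecreasing, and $v$ vanishes near $\partial B$. Composing a primitive of $f$ with $\Psi$ shows that $v\nabla\Psi$ is the gradient of a compactly supported Lipschitz function. Thus, with $\nabla^\perp=(-\partial_2,\partial_1)$,
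$$\operatorname{div}(v\nabla^\perp\Psi)=0,\qquad\int v\nabla\Psi=0 .$$

As in [24], we symmetrize the second identity. Since $G$ is symmetric and invariant under axial translations,
$$\lambda=(\varepsilon W_\varepsilon,0),\qquad W_\varepsilon:=\tfrac12\iint S\,vv .$$
The first identity now says that $\zeta_\varepsilon(r,z-W_\varepsilon t)$ solves (1.1). By (2.4), (2.5) and (3.7), $W_\varepsilon=V_\varepsilon+O(\varepsilon L)$.

Finally, $(X-(1,0))/\varepsilon=x+O(\varepsilon)$ on bounded sets of $x$. Comparing superlevel sets gives
$$\int\Big|\varrho\Big(\frac{X(x)-(1,0)}\varepsilon\Big)-\varrho(x)\Big|\,dx\le C\varepsilon.\tag{4.12}$$
Together with (3.7), this proves the profile estimate. ∎

## 5. Proof of Theorem 3

**(a)** By convexity and (4.4),
$$E(\zeta_\varepsilon)-E(\xi_0)\le\int(\zeta_\varepsilon-\xi_0)\,\mathcal G\zeta_\varepsilon\,d\nu\le CL\delta.$$
Hence $\Delta(\xi(t))=\Delta(\xi_0)\le CL\delta$, and Theorem 2 applies.

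**(b)** *The position.* Choose a smooth, odd, nondecreasing $\alpha$ with $\alpha(z)=z$ for $|z|\le\frac12$ and $\alpha$ constant for $z\ge1$. Choose $0\le\chi\in C_c^\infty((\frac14,2))$ equal to $1$ on $[\frac12,\frac32]$. Put
$$a_\tau(X)=\chi(r)\alpha(z-\tau),\qquad j(t,\tau)=\int a_\tau\,\xi(t)\,d\nu .$$
The function $j$ is $C^1$, and nonincreasing in $\tau$.

Fix $t$, apply Proposition 9 to $\xi=\xi(t)$, and translate so that $\tau_0=0$. Then $|X_0-(1,0)|\le C(\varepsilon+\Delta/L)$. Let $Y=\{|X-(1,0)|<\frac18\}\supset U$. By (4.1) and (4.2),
$$\int\min\{|X-(1,0)|,1\}\,\xi\,d\nu\le C\Big(\varepsilon+\frac\Delta L\Big),\qquad\int_{\Pi\setminus Y}(1+r^2)\xi\,d\nu\le\frac{C\Delta}L.\tag{5.1}$$

We have $\int a_0\tilde\xi\,d\nu=0$ and $|a_0-z_0|\le C\min\{|X-X_0|,1\}$. Therefore
$$j(t,0)=\int(a_0-z_0)(\xi-\tilde\xi)\,d\nu+z_0(\Gamma-1)=O(\Delta/L).$$
Also $-\partial_\tau j=1+O(\Delta/L)$ for $|\tau|\le\frac14$.

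So $j(t,\cdot)$ has a unique zero $\tau(t)$, and $|\tau(t)-\tau_0|\le C\Delta/L$. The implicit function theorem shows that $\tau$ is $C^1$. The first two estimates in (b) follow from (4.11), (3.3) and (5.1).

*The speed.* Use the variables $y=(r^2/2,z)$, in which the velocity is $\nabla_y^\perp\psi$. Differentiating $j(t,\tau(t))=0$ and symmetrizing gives
$$(1+O(\Delta/L))\,\tau'=\frac12\iint\mathcal K\,\xi\xi,\qquad\mathcal K=\nabla_y^\perp G\cdot\nabla a_\tau(y)+\nabla_{y'}^\perp G\cdot\nabla a_\tau(y').\tag{5.2}$$
Since $(\nabla_y+\nabla_{y'})G=(S,0)$, we can also write
$$\mathcal K=\nabla_y^\perp G\cdot\big(\nabla a_\tau(y)-\nabla a_\tau(y')\big)+S\,\partial_za_\tau(y').$$

The kernel $\mathcal K$ vanishes unless $r$ or $r'$ lies in $[\frac14,2]$. Use its first expression for $d\ge\frac18$ and its second for $d<\frac18$. By (2.4) and (2.6),
$$|\mathcal K|\le C(1+r+r')+C\,1_{\{r,r'\le4\}}\log_+(1/d).$$
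By (4.3), $\int|\mathcal K|\,\xi(X')\,d\nu(X')\le C(L+r)$. Hence, by (5.1), the complement of $Y\times Y$ contributes $O(\Delta)$ to (5.2).

On $Y\times Y$ we have $\mathcal K=S$, and we insert (2.4). By (4.3) and (5.1), its error term contributes $O(\varepsilon L+\Delta)$. Its term $L$ contributes $L(\int_Y\xi\,d\nu)^2=L+O(\Delta)$.

It remains to treat $k$. On $Y\times Y$,
$$|k(x-x')|\le C+\ell(X,X_0)+\ell(X',X_0)+\log_+(\varepsilon/d).$$
By (4.2) and (4.3),
$$\Big|\iint_{Y\times Y}k\,\xi\xi-\iint k\,\tilde\xi\tilde\xi\Big|\le C\int_Y\big(1+\ell(X,X_0)\big)|\xi-\tilde\xi|\,d\nu\le C\Delta .$$
Translation invariance in $x$, (4.2) and (3.7) give
$$\iint k\,\tilde\xi\tilde\xi=\iint k\,\tilde w\tilde w=\iint k\,\varrho\varrho+O(\sqrt\Delta+\varepsilon L).$$
By (2.5), the right side of (5.2) is $V_\varepsilon+O(\sqrt\Delta+\varepsilon L)$. Dividing by $1+O(\Delta/L)$ adds an error $O(\Delta)$. This proves (b).

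**(c)** For these data, $\xi_0\in\mathcal A_\varepsilon$, $\Gamma=1$ and $P=\frac12+O(\varepsilon^2)$. Let $w_0$ be $\xi_0$ in core coordinates. By (4.12), $\|w_0-\varrho\|_1\le C\varepsilon$.

Since $w_0$ and $\varrho$ have equal mass, the term $\Lambda$ in (2.3) cancels, and $|E(w_0)-E(\varrho)|\le C\varepsilon$. With (3.7), this gives $\Delta(\xi_0)\le C\varepsilon$. ∎

## References

1. K. Abe, K. Woo, *The Kelvin–Hicks formula from the energy–Casimir principle*, arXiv:2611.32919.
2. C. J. Amick, L. E. Fraenkel, *The uniqueness of Hill's spherical vortex*, Arch. Ration. Mech. Anal. 92 (1986); *The uniqueness of a family of steady vortex rings*, ibid. 100 (1988).
3. D. Benedetto, E. Caglioti, C. Marchioro, *On the motion of a vortex ring with a sharply concentrated vorticity*, Math. Methods Appl. Sci. 23 (2000).
4. T. B. Benjamin, *The alliance of practical and analytical insights into the nonlinear problems of fluid mechanics*, Lecture Notes in Math. 503, Springer, 1976.
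5. A. Burchard, Y. Guo, *Compactness via symmetrization*, J. Funct. Anal. 214 (2004).
6. G. R. Burton, *Rearrangements of functions, maximization of convex functionals, and vortex rings*, Math. Ann. 276 (1987); *Variational problems on classes of rearrangements and multiple configurations for steady vortices*, Ann. Inst. H. Poincaré Anal. Non Linéaire 6 (1989).
7. G. R. Burton, *Vortex-rings of prescribed impulse*, Math. Proc. Cambridge Philos. Soc. 134 (2003).
8. D. Cao, S. Lai, G. Qin, W. Zhan, C. Zou, *Uniqueness and stability of steady vortex rings for 3D incompressible Euler equation*, arXiv:2206.10165.
9. D. Cao, G. Qin, W. Yu, W. Zhan, C. Zou, *Existence, uniqueness and stability of steady vortex rings of small cross-section*, arXiv:2201.08232.
10. D. Cao, G. Qin, W. Zhan, C. Zou, *Remarks on orbital stability of steady vortex rings*, Trans. Amer. Math. Soc. 376 (2023).
11. K. Choi, *Stability of Hill's spherical vortex*, Comm. Pure Appl. Math. 77 (2024).
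12. M. Christ, *A sharpened Riesz–Sobolev inequality*, preprint, 2017.
13. R. Danchin, *Axisymmetric incompressible flows with bounded vorticity*, Russian Math. Surveys 62 (2007).
14. H. Feng, V. Šverák, *On the Cauchy problem for axi-symmetric vortex rings*, Arch. Ration. Mech. Anal. 215 (2015).
15. L. E. Fraenkel, *On steady vortex rings of small cross-section in an ideal fluid*, Proc. Roy. Soc. London A 316 (1970).
16. A. Friedman, B. Turkington, *Vortex rings: existence and asymptotic estimates*, Trans. Amer. Math. Soc. 268 (1981).
17. T. Gallay, V. Šverák, *Arnold's variational principle and its application to the stability of planar vortices*, Anal. PDE 17 (2024).
18. D. Guo, I.-J. Jeong, L. Zhao, *Global dynamics of a single vortex ring*, arXiv:2602.20131.
19. M. Lemou, F. Méhats, P. Raphaël, *Orbital stability of spherical galactic models*, Invent. Math. 187 (2012).
20. E. H. Lieb, M. Loss, *Analysis*, 2nd ed., Amer. Math. Soc., 2001.
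21. P. G. Saffman, *The velocity of viscous vortex rings*, Stud. Appl. Math. 49 (1970).
22. B. Turkington, *On steady vortex flow in two dimensions, I, II*, Comm. Partial Differential Equations 8 (1983).
23. M. R. Ukhovskii, V. I. Yudovich, *Axially symmetric flows of ideal and viscous fluids filling the whole space*, J. Appl. Math. Mech. 32 (1968).
24. G. Wang, *On concentrated traveling vortex pairs with prescribed impulse*, arXiv preprint, May 2022.
25. X. Yan, Y. Yao, *Sharp stability for the interaction energy*, arXiv:2008.07502.
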